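\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremi}{Theorem}
\newtheorem{corollaryi}[theoremi]{Corollary}
\renewcommand{\thetheoremi}{\Alph{theoremi}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Cs}{\ensuremath{\mathrm{C}^\ast}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Q}{\mathcal{Q}}
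\newcommand{\R}{\mathcal{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Oi}{\mathcal{O}_\infty}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*,noitemsep}

\begin{document}

\title{Corona algebras determine $\Oi$-stable \Cs-dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove in ZFC that an $\Oi$-stable \Cs-dynamical system on an exact \Cs-algebra can be reconstructed from its stable corona.
Let $\alpha$ and $\beta$ be actions of a second-countable locally compact group on separable exact \Cs-algebras, one of which absorbs the trivial action on $\Oi$.
We show that the actions induced on the stable coronas are conjugate if and only if the stabilizations of $\alpha$ and $\beta$ are properly cocycle conjugate.
No nuclearity, simplicity, amenability or outerness is assumed, and no classification theorem is used.
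For the trivial group, this answers Sakai's question on isomorphisms of coronas for exact $\Oi$-stable \Cs-algebras.
The proof uses Kazhdan projections to lift an isomorphism of coronas to a sequence of approximate homomorphisms, and an index argument to show that this sequence converges up to unitary equivalence.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Passing from a \Cs-algebra $A$ to its corona $\Q(A)=\M(A)/A$ erases every element of $A$, and it is a basic problem to decide how much of $A$ survives.
A question attributed to Sakai in \cite{Ell74}, see also \cite[Question 4.19]{FGVV}, asks whether separable, simple, non-unital \Cs-algebras with isomorphic coronas must be isomorphic.
Problems of this kind are entangled with set theory.
Under forcing axioms, isomorphisms between coronas have well-behaved liftings \cite{Far11,Vig22}, whereas the Continuum Hypothesis produces automorphisms with no such liftings \cite{PW07,CF14}.
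There are even direct sums of UHF algebras for which the existence of an isomorphism between the coronas is independent of ZFC \cite{AFT26}.
A theorem of ZFC must therefore extract information from an isomorphism that is not given by any formula.

Farah \cite{Far23} and Farah--Szab\'o \cite{FS24} found information of this kind.
They showed that the stable corona $\Q(A\otimes\K)$ detects whether $A$ absorbs a given strongly self-absorbing \Cs-algebra, which settles Sakai's question for stabilizations of strongly self-absorbing \Cs-algebras.
Li, Pagliero and Szab\'o \cite{LPS25} extended this to \Cs-dynamics: the action induced on the stable corona detects absorption of any unitarily regular strongly self-absorbing action.
These results recover one property of an action at a time.
Our main result recovers the action itself.
Below, a cocycle conjugacy is called \emph{proper} if its cocycle is norm-continuous and takes values in the unit plus the algebra.

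\begin{theoremi}\label{thm:A}
Let $G$ be a second-countable locally compact group, and let $\alpha:G\curvearrowright A$ and $\beta:G\curvearrowright B$ be actions on separable exact \Cs-algebras.
Suppose that $\alpha$ is equivariantly $\Oi$-stable.
The following are equivalent:
\begin{enumerate}
\item There is a $G$-equivariant isomorphism $\Q(A\otimes\K)\to\Q(B\otimes\K)$.
\item The actions $\alpha\otimes\id_\K$ and $\beta\otimes\id_\K$ are properly cocycle conjugate.
\end{enumerate}
\end{theoremi}

Thus, in this setting, every cocycle conjugacy invariant of $\alpha\otimes\id_\K$ can be read off from the corona.
This includes the crossed product, the induced action on the primitive ideal space, and amenability of the action.
The case of the trivial group is already of interest.

\begin{corollaryi}\label{cor:B}
Let $A$ and $B$ be separable, stable, exact \Cs-algebras with $A\cong A\otimes\Oi$.
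Then $\Q(A)\cong\Q(B)$ if and only if $A\cong B$.
In particular, Sakai's question has a positive answer for exact $\Oi$-stable \Cs-algebras.
\end{corollaryi}

For Kirchberg algebras satisfying the UCT, Corollary~\ref{cor:B} follows from the six-term sequence and the Kirchberg--Phillips theorem \cite{Phi00}.
Most of the systems in Theorem~\ref{thm:A} lie beyond such classification results, including the dynamical Kirchberg--Phillips theorem \cite{GS24}.
For example, $\mathcal O_2\otimes\K$ and $\Cs_r(\mathbb F_2)\otimes\mathcal O_2\otimes\K$ are both simple, $\mathcal O_2$-stable and $KK$-contractible.
Their coronas are not isomorphic by Corollary~\ref{cor:B}, because only the first algebra is nuclear.

Let us outline the proof, assuming that $A$ and $B$ are already stable.
Let $\Phi:\Q(A)\to\Q(B)$ be an equivariant isomorphism.
We place a sequence of multipliers of $A$ along the diagonal and label the $j$-th block by the $j$-th irreducible representation of a property (T) group.
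After applying $\Phi$, a Kazhdan projection can still locate that block.
When $B$ is exact, this gives a $*$-homomorphism between the coronas of $c_0(\N,A)$ and $c_0(\N,B)$, which we call a \emph{lift} of $\Phi$ (Theorem~\ref{thm:lift}).
It restricts to a sequence of approximate homomorphisms $A\to B$.

The main difficulty is that this sequence has no evident reason to converge.
We overcome it by proving that any two lifts of $\Phi$ are unitarily equivalent on $A$ (Theorem~\ref{thm:uniqueness}).
A second use of the labels shows that each lift dominates every completely positive map that can be cut out of $\Phi$ at infinity.
As a result, two lifts give rise to two full projections in a relative commutant.
These projections have the same $K_0$-class, because they are the defects of two isometries that are conjugate in a quotient.
Here $\Oi$-stability allows us to conclude that they are equivalent.
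Reparametrizing a lift gives another lift, so the sequence converges up to unitary equivalence, and an Elliott intertwining completes the argument.

Several ingredients have precedents.
Sums of finite-dimensional representations of property (T) groups were used to study extensions by Wassermann \cite{Was91} and Manuilov--Thomsen \cite{MT07}, and to study coronas in \cite{Far23,FS24}.
In particular, \cite[Theorem 4.4]{FS24} uses them to map a relative commutant in the stable corona to a sequence algebra.
That construction works with the standard representations, while we have to work with their images under an unknown map.
Our use of exactness resembles the argument of Higson--Lafforgue--Skandalis \cite{HLS02}.
The comparison of projections in relative commutants, and the convergence criterion by reparametrization, follow ideas from \cite{Phi00,Gab20,Sza21}.


\section{Preliminaries on \Cs-dynamics and sequence algebras}

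\begin{notation}
We fix a second-countable locally compact group $G$ and an increasing sequence of compact sets $K_n\subseteq G$ whose interiors cover $G$.
Actions on separable \Cs-algebras are point-norm continuous.
The induced actions on multiplier algebras, coronas and sequence algebras need not be, and they are denoted by the same letter.
A superscript $\alpha$ indicates fixed points.
We write $\omega:\M(A)\to\Q(A)$ for the quotient map, $x\equiv y$ if $\omega(x)=\omega(y)$, and $\tilde A=A+\mathbb C\1\subseteq\M(A)$.
By \cite[Theorem 2]{Bro00}, if the orbit map of $\omega(x)$ is norm-continuous, then so is that of $x$.
\end{notation}

An action is \emph{strongly stable} if it is conjugate to its tensor product with $\id_\K$.
\emph{In Sections 1--4, $\alpha:G\curvearrowright A$ and $\beta:G\curvearrowright B$ denote strongly stable actions on nonzero separable \Cs-algebras.}
Notation introduced for $A$ is also used for $B$.

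\begin{notation}\label{not:repeat}
Fix isometries $t_\nu\in\M(A)^\alpha$, $\nu\geq1$, with $\sum_\nu t_\nu t_\nu^*=\1$ strictly.
Note that $\|at_\nu\|\to0$ for all $a\in A$.
For $x\in\M(A)$ and $N\geq 1$ we set
\[
x^\infty=\sum_\nu t_\nu xt_\nu^*,\qquad q_N=\sum_{\nu\leq N}t_\nu t_\nu^*.
\]
A map of the form $x\mapsto x^\infty$, for any such family of isometries, is called a \emph{repeat}.
Compositions of repeats are repeats, and any two repeats are conjugate by a unitary in $\M(A)^\alpha$.
The isometries
\[
S=\sum_\nu t_{\nu+1}t_\nu^*,\qquad S_0=\sum_\nu t_{2\nu}t_\nu^*,\qquad S_1=\sum_\nu t_{2\nu-1}t_\nu^*
\]
are fixed by $\alpha$ and commute with every $x^\infty$.
For a finite column $b=(b_i)_{i\leq d}$ over $\M(A)$, we put $b^\flat=\sum_{i\leq d}t_ib_i$.
Then
\[
\|x^\infty b^\flat\|=\|(x\otimes\1)b\|\quad\text{and}\quad (b^\flat)^*x^\infty b^\flat=b^*(x\otimes\1)b.
\]
\end{notation}

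Most of the argument takes place in the following algebra.

\begin{definition}
Let
\[
\R(A)=\ell^\infty(\N,\M(A))/c_0(\N,A)=\Q(c_0(\N,A)).
\]
We write $(x_n)_n$ for a sequence representing $x\in\R(A)$, and $\iota:\M(A)\to\R(A)$ for the inclusion of constant sequences.
The maps $\omega_n:\R(A)\to\Q(A)$, $\omega_n(x)=\omega(x_n)$, are well defined.
The intersection of their kernels is the sequence algebra $A_\infty=\ell^\infty(\N,A)/c_0(\N,A)$.
A map $r:\N\to\N$ with $r(n)\to\infty$ induces an equivariant endomorphism $r^*$ of $\R(A)$ by $(r^*x)_n=x_{r(n)}$.
\end{definition}

An element $x\in\R(A)$ is fixed exactly when $\alpha_g(x_n)-x_n$ belongs to $A$ and tends to zero for each $g$.
By \cite{Bro00}, applied to $c_0(\N,A)$, the convergence is then uniform on compact sets.
We shall often use Kasparov's lemma \cite[Lemma 1.4]{Kas88}: given a separable subset of $\M(A)$, there is an approximate unit $(e_k)_k$ of $A$ with $e_{k+1}e_k=e_k$ that asymptotically commutes with this set and is asymptotically invariant, uniformly on compact subsets of $G$.

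\begin{lemma}\label{lem:basic}
The following statements hold.
\begin{enumerate}
\item Given separable subsets $C\subseteq\R(A)$ and $C_0\subseteq A_\infty$, there is a positive contraction $h\in A_\infty^\alpha$ that commutes with $C$ and satisfies $hy=yh=y$ for all $y\in C_0$.
\item For every bounded sequence $u_n\in\Q(A)^\alpha$, there is $u\in\R(A)^\alpha$ with $\omega_n(u)=u_n$ for all $n$.
\item Let $\f_1,\f_2:D\to A_\infty$ be $*$-homomorphisms from a separable \Cs-algebra.
Suppose that $v\in\R(A)^\alpha$ is a contraction with
\[
v\f_1(d)=\f_2(d)v,\qquad v^*v\f_1(d)=\f_1(d),\qquad vv^*\f_2(d)=\f_2(d)
\]
for all $d\in D$.
Then $\f_2=\Ad(W)\circ\f_1$ for some $W\in\U(\1+A_\infty^\alpha)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i): Choose dense sequences in $C$ and $C_0$.
Use Kasparov's lemma to pick $h_n$ that works up to $1/n$ for the $n$-th coordinates of their first $n$ terms, and for $g\in K_n$.

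(ii): Choose a bounded sequence of lifts $\tilde u_n\in\M(A)$.
The set of all $\alpha_g(\tilde u_n)-\tilde u_n$ with $g\in K_n$ is a compact subset of $A$.
By Kasparov's lemma there is a positive contraction $h_n\in A$ such that $(\1-h_n)\tilde u_n$ is invariant up to $1/n$ over $K_n$.
These elements represent $u$.

(iii): Let $h\in A_\infty^\alpha$ be a positive contraction acting as a unit on $\f_2(D)$.
If $\nu(n)$ grows fast enough, then the isometry $t=(t_{\nu(n)})_n\in\R(A)^\alpha$ satisfies $ht=hvt=0$.
The contractions $x_1=thv$ and $x_2=th$ lie in $A_\infty^\alpha$ and have square zero.
Hence
\[
W_i=x_i-x_i^*+(\1-x_i^*x_i-x_ix_i^*)^{1/2}
\]
is a unitary in $\1+A_\infty^\alpha$.
Since $x_i^*x_i\f_i(d)=\f_i(d)$, we have $W_i\f_i(d)=x_i\f_i(d)$.
It follows that $W_i\f_i(d)W_i^*=t\f_2(d)t^*$ for $i=1,2$, so $W=W_2^*W_1$ works.
\end{proof}

An action is \emph{equivariantly $\Oi$-stable} if it is cocycle conjugate to its tensor product with $\id_{\Oi}$.
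The trivial action on $\Oi$ is strongly self-absorbing and unitarily regular, so the main result of \cite{LPS25} specializes as follows.

\begin{theorem}[{see \cite[Theorem A]{LPS25}}]\label{thm:LPS}
Let $\delta:G\curvearrowright D$ be a strongly stable action on a nonzero separable \Cs-algebra.
Then $\delta$ is equivariantly $\Oi$-stable if and only if for every separable subset $C\subseteq\Q(D)$ there is a unital embedding of $\Oi$ into $\Q(D)^\delta$ that commutes with $C$.
\end{theorem}

The next lemma is the way in which $\Oi$-stability will let us compress many copies of an element into one.

\begin{lemma}\label{lem:rows}
Suppose that $\alpha$ is equivariantly $\Oi$-stable.
\begin{enumerate}
\item Given $N\geq1$, a finite set $F\subset A$, a compact set $K\subseteq G$ and $\e>0$, there is $R\in\M(A)$ with $R^*R=q_N$ such that for all $a\in F$ and $g\in K$,
\[
\|R^*aR-q_Na^\infty\|\leq\e,\qquad \|a(\alpha_g(R)-R)\|+\|(\alpha_g(R)-R)a\|\leq\e.
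\]
\item Given $c\in A_\infty^\alpha$ and a separable subset $C\subseteq A_\infty+\mathbb C\1$, there is $v\in A_\infty^\alpha$ such that $v^*yv$ is represented by $(c_n^*y_n^\infty c_n)_n$ for every $y\in C$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i): By \cite[Theorem 4.7]{Sza18a}, in the form of \cite[Theorem 1.5]{LPS25}, there are unital $*$-homomorphisms $\f_m:\Oi\to\M(A)$ with the following properties for each $d\in\Oi$.
One has $\|[\f_m(d),a]\|\to0$ for $a\in A$, and $\alpha_g(\f_m(d))-\f_m(d)\to0$ strictly, uniformly on compact sets.
If $s_\nu$ are the generators of $\Oi$, then $R=\sum_{\nu\leq N}\f_m(s_\nu)t_\nu^*$ works for large $m$.

(ii): Choose $N_n$ with $\|(\1-q_{N_n})c_n\|\leq1/n$, and fix a dense sequence in $C$.
By (i) there is $R_n$ with $R_n^*R_n=q_{N_n}$ such that $\|R_n^*y_nR_n-q_{N_n}y_n^\infty\|\leq1/n$ for the first $n$ terms $y$ of that sequence, and $\|(\alpha_g(R_n)-R_n)c_n\|\leq1/n$ for $g\in K_n$.
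Take $v=(R_nc_n)_n$.
\end{proof}

We finish by recalling two known results.
A projection $p$ is \emph{properly infinite} if $p\oplus p$ is Murray--von Neumann subequivalent to $p$.

\begin{theorem}[{see \cite{Cun81}, \cite[Proposition 4.1.4]{Ror02}}]\label{thm:Cuntz}
Two full, properly infinite projections in a \Cs-algebra that have the same $K_0$-class are Murray--von Neumann equivalent.
\end{theorem}

A \emph{proper cocycle morphism} $(\f,u):(A,\alpha)\to(B,\beta)$ consists of a $*$-homomorphism $\f:A\to B$ and a norm-continuous $\beta$-cocycle $u:G\to\U(\1+B)$ with $\Ad(u_g)\circ\beta_g\circ\f=\f\circ\alpha_g$.
It is a \emph{proper cocycle conjugacy} if $\f$ is an isomorphism.
Composition is given by $(\psi,u')\circ(\f,u)=(\psi\circ\f,\psi(u)u')$, where $\psi$ is extended unitally.
We say that $(\f,u)$ and $(\f',u')$ are \emph{properly approximately unitarily equivalent} if there are $V_n\in\U(\1+B)$ with $\Ad(V_n)\circ\f\to\f'$ pointwise and $V_nu_g\beta_g(V_n)^*\to u'_g$ uniformly on compact sets.

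\begin{theorem}[{see \cite[Section 4]{Sza21}}]\label{thm:Elliott}
Let $(\f,u):(A,\alpha)\to(B,\beta)$ and $(\psi,u'):(B,\beta)\to(A,\alpha)$ be proper cocycle morphisms.
If both compositions are properly approximately unitarily equivalent to $(\id,\1)$, then $(\f,u)$ is properly approximately unitarily equivalent to a proper cocycle conjugacy.
\end{theorem}


\section{Probes and lifts}

In this section we introduce the maps with which we pass between $\Q(A)$ and $\R(A)$, and show that they behave well under composition.

\begin{definition}
A \emph{probe} for $\alpha$ is an element $c\in\R(A)^\alpha$ such that $\iota(a^\infty)c=0$ for all $a\in A$.
It defines an equivariant completely positive map
\[
\Psi_c:\Q(A)\to\R(A),\qquad\Psi_c(\omega(x))=c^*\iota(x^\infty)c.
\]
A probe is called \emph{compact} if it belongs to $A_\infty$.
\end{definition}

Informally, $\Psi_c$ takes many copies of a multiplier and compresses them to regions that move off to infinity.
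If $c$ is a probe and $h\in A_\infty^\alpha$, then $ch$ is a compact probe and $\Psi_{ch}=h^*\Psi_c(\cdot)h$.
Also, $r^*c$ is a probe and $r^*\circ\Psi_c=\Psi_{r^*c}$ whenever $r(n)\to\infty$.

\begin{lemma}\label{lem:probe-sum}
Given a probe $c$ and $w_0,w_1\in\Q(A)^\alpha$, there is a probe $c'$ with
\[
\Psi_{c'}(\xi)=\Psi_c(w_0^*\xi w_0+w_1^*\xi w_1),\qquad\xi\in\Q(A).
\]
\end{lemma}
\begin{proof}
Choose lifts $\tilde w_i\in\M(A)$.
Since $\alpha_g(\tilde w_i)-\tilde w_i\in A$ and $A\tilde w_i\subseteq A$, each $c_i=\iota(\tilde w_i^\infty)c$ is a probe.
Take $c'=\iota(S_0)c_0+\iota(S_1)c_1$.
\end{proof}

\begin{notation}
Let $d_j=p_j^2+p_j$, where $p_j$ is the $j$-th prime.
These numbers will be dimensions of representations in the next section.
Enumerate the isometries $t_\nu$ as $t_{j,i}$ with $j\geq1$ and $1\leq i\leq d_j$, and define
\[
\tilde\Delta:\ell^\infty(\N,\M(A))\to\M(A),\qquad\tilde\Delta((x_j)_j)=\sum_j\sum_{i\leq d_j}t_{j,i}x_jt_{j,i}^*.
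\]
This map sends $c_0(\N,A)$ into $A$, so it induces a unital equivariant $*$-homomorphism $\Delta:\R(A)\to\Q(A)$.
On constant sequences, $\tilde\Delta$ is a repeat.
\end{notation}

The following proposition expresses $\Delta\circ\Psi_c$ in terms of the algebraic structure of the corona alone.
This is what allows us to transport it along an arbitrary equivariant $*$-homomorphism.

\begin{proposition}\label{prop:absorb}
Suppose that $\alpha$ is equivariantly $\Oi$-stable.
For every probe $c$ and every separable subset $C\subseteq\Q(A)$, there are $w_0,w_1\in\Q(A)^\alpha$ with
\[
\Delta(\Psi_c(\xi))=w_0^*\xi w_0+w_1^*\xi w_1,\qquad\xi\in C.
\]
\end{proposition}
\begin{proof}
Choose a unitary $W\in\M(A)^\alpha$ with $\tilde\Delta(x^\infty,x^\infty,\dots)=Wx^\infty W^*$ for all $x$, and put $\hat c=W^*\tilde\Delta((c_n)_n)$.
Then $\omega(\hat c)$ is fixed, $a^\infty\hat c\in A$ for all $a\in A$, and
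\[
\Delta(\Psi_c(\omega(x)))=\omega(\hat c^*x^\infty\hat c),\qquad x\in\M(A).
\]
Choose increasing finite sets $F_k\ni\1$ of contractions in $\M(A)$ such that the closed span of $\omega(\bigcup_kF_k)$ contains $C$.
By Kasparov's lemma and continuity of the square root, there is an approximate unit $(e_k)_{k\geq1}$ with $e_{k+1}e_k=e_k$ such that, with $e_0=0$, the elements $f_k=(e_k-e_{k-1})^{1/2}$ satisfy
\[
\|[f_k,x]\|\leq2^{-k},\qquad\|\alpha_g(f_k)-f_k\|\leq2^{-k}\qquad(x\in F_k,\ g\in K_k).
\]
We have $\sum_kf_k^2=\1$ strictly, and $f_kf_l=0$ for $|k-l|\geq2$.
Since $f_k^\infty\hat c\in A$, there is $N_k$ such that $y_k=(\1-q_{N_k})f_k^\infty\hat c$ has norm at most $2^{-k}$.
Lemma~\ref{lem:rows}(i) gives contractions $R_k$ such that $a_k=f_kR_k\in A$ satisfies
\begin{equation}\label{eq:ak}
\|a_k^*xa_k-q_{N_k}(f_kxf_k)^\infty\|\leq2^{-k},\qquad\|\alpha_g(a_k)-a_k\|\leq2^{1-k}
\end{equation}
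for $x\in F_k$ and $g\in K_k$.

Let $v_0$ be the sum of the $a_k$ over even $k$, and $v_1$ the sum over odd $k$.
We check that these series converge strictly.
Let $v$ be a finite sum of terms $a_k$ of the same parity with $k\geq N\geq2$.
These terms satisfy $a_k^*a_l=0$ for $k\neq l$, so \eqref{eq:ak} with $x=\1$ gives
\[
v^*v\leq(\1-e_{N-1})^\infty+2^{1-N}.
\]
Also $v=(\1-e_{N-2})v$.
Hence the partial sums are bounded, and $\|va\|$ and $\|av\|$ tend to zero as $N\to\infty$ for every $a\in A$.
By \eqref{eq:ak}, the elements $\omega(v_i)$ are fixed.

Let $x\in F_m$.
If $k\neq l$ have the same parity and $\max(k,l)\geq m$, then $\|f_kxf_l\|\leq2^{-\max(k,l)}$.
The off-diagonal terms of $v_i^*xv_i$ therefore form an absolutely convergent series in $A$.
Together with \eqref{eq:ak}, this gives
\[
v_0^*xv_0+v_1^*xv_1\equiv\sum_kq_{N_k}(f_kxf_k)^\infty.
\]
Now $\sum_ky_k^*x^\infty y_k\in A$, and $\sum_kf_kxf_k-x=\sum_kf_k[x,f_k]\in A$.
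Consequently
\[
\hat c^*(v_0^*xv_0+v_1^*xv_1)\hat c\equiv\hat c^*\Big(\sum_kf_kxf_k\Big)^\infty\hat c\equiv\hat c^*x^\infty\hat c.
\]
The claim follows with $w_i=\omega(v_i\hat c)$, by linearity and continuity.
\end{proof}

\begin{definition}\label{def:lift}
Let $\Phi:\Q(A)\to\Q(B)$ be a unital equivariant $*$-homomorphism.
A \emph{lift} of $\Phi$ is an equivariant, not necessarily unital, $*$-homomorphism $\Theta:\R(A)\to\R(B)$ with the following properties.
\begin{enumerate}[label=\textup{(L\arabic*)}]
\item There are isometries $u_n\in\Q(B)^\beta$ with $\omega_n(\Theta(x))=u_n\Phi(\omega_n(x))u_n^*$ for all $x\in\R(A)$ and $n\geq1$.
\item For every separable subset $C\subseteq\R(A)$, there is a probe $c$ for $\beta$ such that $\Theta=\Psi_c\circ\Phi\circ\Delta$ on $C$.
\end{enumerate}
\end{definition}

By (L1), every lift maps $A_\infty$ into $B_\infty$.

\begin{lemma}\label{lem:calculus}
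Suppose that $\alpha$ and $\beta$ are equivariantly $\Oi$-stable, and let $\Theta$ be a lift of $\Phi:\Q(A)\to\Q(B)$.
\begin{enumerate}
\item The identity map on $\R(A)$ is a lift of the identity map on $\Q(A)$.
\item For every probe $c$ for $\alpha$ and every separable subset $C\subseteq\Q(A)$, there is a probe $c'$ for $\beta$ with $\Theta\circ\Psi_c=\Psi_{c'}\circ\Phi$ on $C$.
\item If $\Theta'$ is a lift of a map $\Phi'$ defined on $\Q(B)$, then $\Theta'\circ\Theta$ is a lift of $\Phi'\circ\Phi$.
\item For every strictly increasing $r:\N\to\N$, there is a lift $\Theta_r$ of $\Phi$ with $\Theta_r\circ\iota=r^*\circ\Theta\circ\iota$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\ell:\N\to\N$ tends to infinity, then $c=(t_1t_{\ell(n),1})_n$ is a probe and
\begin{equation}\label{eq:ell}
\ell^*=\Psi_c\circ\Delta.
\end{equation}
Taking $\ell=\id$ proves (i).

(ii): By (L2) and Proposition~\ref{prop:absorb}, there are a probe $c''$ and $w_0,w_1\in\Q(A)^\alpha$ such that for $\xi\in C$,
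\[
\Theta(\Psi_c(\xi))=\Psi_{c''}\big(\Phi(\Delta(\Psi_c(\xi)))\big)=\Psi_{c''}\Big(\sum_{i=0,1}\Phi(w_i)^*\Phi(\xi)\Phi(w_i)\Big).
\]
Now apply Lemma~\ref{lem:probe-sum}.

(iii): Condition (L1) holds with the isometries $u_n'\Phi'(u_n)$.
Condition (L2) follows from (L2) for $\Theta$ and (ii) for $\Theta'$.

(iv): Let $\ell(m)=\min\{n\mid r(n)\geq m\}$ and $\Theta_r=r^*\circ\Theta\circ\ell^*$.
Since $\ell\circ r=\id$, condition (L1) holds with the isometries $u_{r(n)}$.
Condition (L2) follows from \eqref{eq:ell}, part (ii), and $r^*\circ\Psi_{c'}=\Psi_{r^*c'}$.
Finally, $\ell^*\circ\iota=\iota$.
\end{proof}


\section{Kazhdan projections}

In this section we use property (T) twice.
We first construct lifts, and then show that lifts of isomorphisms lose no information about $A$.

\begin{notation}\label{not:T}
Let $\Gamma=\mathrm{SL}_3(\mathbb Z)$, and fix a finite symmetric generating set $\mathcal S\subset\Gamma$ containing the identity.
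We write $\E_s$ for the average over $s\in\mathcal S$.
By property (T), see \cite{BHV08}, there is $\theta\in(0,1)$ such that
\begin{equation}\label{eq:gap}
\|\E_s\,\rho(s)-P_\rho\|\leq\theta
\end{equation}
for every unitary representation $\rho$ of $\Gamma$, where $P_\rho$ is the projection onto the invariant vectors.
Fix a continuous function $f:[-1,1]\to[0,1]$ that vanishes on $[-1,\sqrt\theta]$ and satisfies $f(1)=1$.
Then $P_\rho=f(\E_s\,\rho(s))$.

The action of $\Gamma$ on the projective plane over $\mathbb F_{p_j}$ is doubly transitive.
The functions of mean zero thus carry an irreducible representation $\pi_j:\Gamma\to\U(M_{d_j})$.
These representations are pairwise inequivalent.
We denote by $\bar\pi_j$ the entrywise conjugate of $\pi_j$.

There is a unital $*$-homomorphism $\prod_jM_{d_j}\to\M(A)^\alpha$ that sends the matrix units of $M_{d_j}$ to $t_{j,i}t_{j,k}^*$, with sums converging strictly.
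Its range commutes with that of $\tilde\Delta$.
For $\gamma\in\Gamma$, let $U_\gamma$ be the image of $(\pi_j(\gamma))_j$, and let $z_j$ be the image of the unit of $M_{d_j}$.
Let $w_j$ be the column with entries $d_j^{-1/2}t_{j,i}$ for $i\leq d_j$.
Then $w_j^*w_j=\1$ and $(z_j\otimes\1)w_j=w_j$, so $\|(a\otimes\1)w_j\|\to0$ for all $a\in A$.
A direct computation and Schur's lemma give
\begin{equation}\label{eq:w}
\begin{gathered}
(U_\gamma\otimes\bar\pi_j(\gamma))w_j=w_j,\qquad(\tilde\Delta((x_n)_n)\otimes\1)w_j=w_jx_j,\\
f\big(\E_s\,U_s\otimes\bar\pi_j(s)\big)=w_jw_j^*.
\end{gathered}
\end{equation}
\end{notation}

The next lemma is the only place where exactness enters.
Estimates of this kind are familiar from the theory of quantum expanders; compare \cite{Pis14}.

\begin{lemma}\label{lem:exact}
If $B$ is exact and $b_s\in B$ are contractions for $s\in\mathcal S$, then
\[
\limsup_{j\to\infty}\|\E_s\,b_s\otimes\bar\pi_j(s)\|\leq\sqrt\theta.
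\]
\end{lemma}
\begin{proof}
A faithful representation of $B$ is a pointwise limit of completely positive contractions that factor through matrix algebras by completely positive contractions \cite{BO08}.
It therefore suffices to treat $b_s\in M_N$.
Identify $\mathbb C^N\otimes\mathbb C^{d_j}$ with the $N\times d_j$ matrices, so that $b_s\otimes\bar\pi_j(s)$ acts by $T\mapsto b_sT\pi_j(s)^*$.
Let $T$ and $T'$ have Hilbert--Schmidt norm one, with polar decompositions $T=va$ and $T'=v'a'$, and put $y=v'^*b_sv$.
The Cauchy--Schwarz inequality gives
\begin{align*}
|\Tr(T'^*b_sT\pi_j(s)^*)|^2&\leq\|a'^{1/2}ya^{1/2}\|_2^2\,\|a^{1/2}\pi_j(s)^*a'^{1/2}\|_2^2\\
&\leq\Tr(a'\pi_j(s)a\pi_j(s)^*).
\end{align*}
Since $\pi_j$ is irreducible, \eqref{eq:gap} for $\Ad\circ\pi_j$ shows that the average of the last expression is at most $\Tr(a)\Tr(a')/d_j+\theta$.
Both $a$ and $a'$ have rank at most $N$, hence trace at most $\sqrt N$.
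Thus $\|\E_s\,b_s\otimes\bar\pi_j(s)\|^2\leq N/d_j+\theta$.
\end{proof}

\begin{theorem}\label{thm:lift}
If $B$ is exact, then every unital equivariant $*$-homomorphism $\Phi:\Q(A)\to\Q(B)$ has a lift.
\end{theorem}
\begin{proof}
For $s\in\mathcal S$, choose contractions $V_s\in\M(B)$ that lift $\Phi(\omega(U_s))$ and satisfy $V_{s^{-1}}=V_s^*$.
Define elements of $\M(B)\otimes M_{d_j}$ by
\[
X_j=\E_s\,V_s\otimes\bar\pi_j(s),\qquad P_j=f(X_j).
\]
Let $w_j'=\Phi(\omega(w_j))$, which is an isometric column over $\Q(B)^\beta$.
By \eqref{eq:w},
\begin{equation}\label{eq:modB}
\omega(P_j)=w_j'w_j'^*,\qquad(\Phi(\Delta(x))\otimes\1)w_j'=w_j'\Phi(\omega_j(x))\quad(x\in\R(A)).
\end{equation}

We now study the sequence $(P_j)_j$ in norm.
Consider the quotient of $\prod_j\M(B)\otimes M_{d_j}$ by the sequences that tend to zero.
Let $\mathcal C$ be the \Cs-subalgebra generated by the constant sequences $y\otimes\1$, for $y\in\M(B)$, and the unitaries $L_\gamma=(\1\otimes\bar\pi_j(\gamma))_j$.
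The closed span $\mathcal I$ of the elements $(b\otimes\1)L_\gamma$, for $b\in B$, is an ideal of $\mathcal C$.
Put $X=(X_j)_j\in\mathcal C$ and $P=f(X)$.

Let $(e_m)_m$ be an approximate unit of $B$.
Then $(e_m\otimes\1)_m$ is an approximate unit of $\mathcal I$, and Lemma~\ref{lem:exact} gives $\|(e_m\otimes\1)X(e_m\otimes\1)\|\leq\sqrt\theta$.
So $X$ acts on $\mathcal I$ as a multiplier of norm at most $\sqrt\theta$, and hence
\begin{equation}\label{eq:PI}
P\mathcal I=\mathcal IP=0.
\end{equation}
The quotient $\mathcal C/\mathcal I$ receives a $*$-homomorphism from $\Q(B)$ that commutes with the $L_\gamma$.
The image of $X$ there is the average over $\mathcal S$ of the unitary representation $\gamma\mapsto\Phi(\omega(U_\gamma))L_\gamma$.
It follows that the elements
\[
P^2-P,\qquad\beta_g(P)-P,\qquad[P,y\otimes\1]
\]
belong to $\mathcal I$, for all $g\in G$ and all $y\in\M(B)$ with $\omega(y)\in\Phi(\Delta(\R(A)))$.
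By \eqref{eq:PI} they also annihilate $\mathcal I$, so they are zero.

By strong stability there are columns $Y_j$ of length $d_j$ over $\M(B)^\beta$ with $Y_j^*Y_j=\1$ and $Y_jY_j^*=\1\otimes\1$.
Set $c_j=(P_jY_j)^\flat$.
The differences $\beta_g(c_j)-c_j$ lie in $B$ by \eqref{eq:modB}, and they tend to zero because $\beta_g(P)=P$.
For $b\in B$, the elements $b^\infty c_j$ lie in $B$ and tend to zero by \eqref{eq:PI}.
Thus $c=(c_j)_j$ is a probe.

Define $\Theta=\Psi_c\circ\Phi\circ\Delta$.
If $y\in\M(B)$ lifts $\Phi(\Delta(x))$, then $\Theta(x)$ is represented by the sequence $Y_j^*P_j(y\otimes\1)P_jY_j$.
By \eqref{eq:modB}, condition (L1) holds with $u_j=\omega(Y_j)^*w_j'$.
In particular, each coordinate of $\Theta(x)\Theta(x')-\Theta(xx')$ lies in $B$.
These coordinates tend to zero, because $P$ is a projection that commutes with $y\otimes\1$.
Hence $\Theta$ is a $*$-homomorphism, and it is a lift of $\Phi$.
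\end{proof}

Condition (L1) does not see the ideal $A_\infty$, so a priori a lift could even vanish there.
The next result rules this out, and it is the main technical step of the article.

\begin{proposition}\label{prop:dominate}
Suppose that $\alpha$ is equivariantly $\Oi$-stable, and let $\Lambda$ be a lift of the identity map on $\Q(A)$.
For every separable subset $C\subseteq A_\infty$, there is $v\in A_\infty^\alpha$ with $v^*\Lambda(y)v=y$ for all $y\in C$.
\end{proposition}
\begin{proof}
We may assume that $C$ is countable.
Enumerate it, and fix a representing sequence $(y_n)_n$ in $A$ for each $y\in C$.
We also fix a representing sequence $(\Lambda_n(x))_n$ of $\Lambda(x)$ for each $x\in\R(A)$.
The symbol $\approx$ means that the norm of the difference tends to zero as $n\to\infty$.

\emph{Step 1: Finding a labelled copy of $C$ far out.}
Partition $\N$ into infinite sets $I_n$ and put $Z_n=\sum_{j\in I_n}z_j$.
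For $\gamma\in\Gamma$ and $y\in C$, consider the following elements of $\R(A)$:
\[
Z=(Z_n)_n,\qquad\hat U_\gamma=(U_\gamma Z_n)_n,\qquad\hat y=\big(Z_n\tilde\Delta(y_n,y_n,\dots)\big)_n.
\]
Let $\tilde u_n\in\M(A)$ be contractions that lift the isometries from (L1).
The elements
\[
\tilde u_n^*\tilde u_n-\1,\qquad\alpha_g(\tilde u_n)-\tilde u_n,\qquad\Lambda_n(x)\tilde u_n-\tilde u_nx_n
\]
belong to $A$, and the second one depends continuously on $g$.
Recall that $\|(a\otimes\1)w_j\|\to0$ for all $a\in A$.
Using \eqref{eq:w}, we can therefore choose $j_n\in I_n$ so large that the columns $b_n=(\tilde u_n\otimes\1)w_{j_n}$ satisfy
\begin{equation}\label{eq:bn}
\begin{gathered}
b_n^*b_n\approx\1,\qquad\alpha_g(b_n)\approx b_n,\\
(\Lambda_n(\hat U_s)\otimes\bar\pi_{j_n}(s))b_n\approx b_n,\qquad(\Lambda_n(\hat y)\otimes\1)b_n\approx b_ny_n
\end{gathered}
\end{equation}
for all $g\in G$, $s\in\mathcal S$ and $y\in C$.
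Taking $s$ to be the identity gives $(\Lambda_n(Z)\otimes\1)b_n\approx b_n$.

\emph{Step 2: This copy comes from a single block.}
Let $p=(z_{j_n})_n$ and $p'=Z-p$.
These projections commute with all $\hat U_\gamma$ and $\hat y$.
We claim that $b_n'=(\Lambda_n(p')\otimes\1)b_n$ tends to zero.
Put
\[
T_n=\E_s\,\Lambda_n(\hat U_sp')\otimes\bar\pi_{j_n}(s).
\]
By \eqref{eq:bn} we have $T_nb_n'\approx b_n'$, so it suffices to show that $\limsup_n\|T_n\|\leq\theta$.

By (L2), there is a probe $c$ such that $\Lambda_n(\hat U_sp')\approx c_n^*\rho_sc_n$ for $s\in\mathcal S$, where
\[
\rho_\gamma=\tilde\Delta\big((U_\gamma(Z_m-z_{j_m}))_m\big)^\infty,\qquad\gamma\in\Gamma.
\]
Let $J=\N\setminus\{j_m\mid m\geq1\}$.
The sets $I_m$ are disjoint, so $\rho_\gamma$ is the image of $(\pi_j(\gamma))_{j\in J}$ under a $*$-homomorphism defined on $\prod_{j\in J}M_{d_j}$.
For $j\in J$, the representation $\pi_j\otimes\bar\pi_{j_n}$ has no nonzero invariant vectors.
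Hence $\|\E_s\,\rho_s\otimes\bar\pi_{j_n}(s)\|\leq\theta$ by \eqref{eq:gap}.
Moreover $\rho_s=\rho_1\rho_s\rho_1$, and
\[
\limsup_n\|\rho_1c_n\|^2=\limsup_n\|\Lambda_n(p')\|\leq1.
\]
This proves the claim.
It follows that $(\Lambda_n(p)\otimes\1)b_n\approx b_n$, and hence by \eqref{eq:bn},
\begin{equation}\label{eq:copy}
y_n\approx b_n^*(\Lambda_n(\hat yp)\otimes\1)b_n,\qquad y\in C.
\end{equation}

\emph{Step 3: Removing the multiplicities.}
The element $\hat yp$ is represented by $\sum_it_{j_n,i}y_nt_{j_n,i}^*$, so it lies in $A_\infty$.
Let $h\in A_\infty^\alpha$ act as a unit on $C$, and put $k_n=\sum_{i\leq d_{j_n}}t_ih_nt_{j_n,i}^*$.
Then $(k_n)_n\in A_\infty^\alpha$, and $\hat yp$ is represented by $k_n^*y_n^\infty k_n$.
Lemma~\ref{lem:rows}(ii) gives $v_1\in A_\infty^\alpha$ with $\hat yp=v_1^*yv_1$ for all $y\in C$.

Now put $k_n'=((\Lambda_n(v_1)\otimes\1)b_n)^\flat$.
Since $\Lambda(v_1)\in A_\infty^\alpha$, \eqref{eq:bn} shows that $(k_n')_n\in A_\infty^\alpha$.
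Equation \eqref{eq:copy} becomes $y_n\approx k_n'^*\Lambda_n(y)^\infty k_n'$.
Applying Lemma~\ref{lem:rows}(ii) to the set $\Lambda(C)\subseteq A_\infty$ yields $v$.
\end{proof}

We can now deduce the maximality property described in the introduction.

\begin{corollary}\label{cor:maximal}
Suppose that $A$ is exact and that $\alpha$ and $\beta$ are equivariantly $\Oi$-stable.
Let $\Theta$ be a lift of an equivariant isomorphism $\Phi:\Q(A)\to\Q(B)$.
For every compact probe $c$ for $\beta$, there is $v\in B_\infty^\beta$ with
\[
\Psi_c(\Phi(\omega(a^\infty)))=v^*\Theta(\iota(a))v,\qquad a\in\tilde A.
\]
\end{corollary}
\begin{proof}
Denote the left-hand side by $\kappa(a)\in B_\infty$.
By Theorem~\ref{thm:lift}, there is a lift $\Theta'$ of $\Phi^{-1}$.
Lemma~\ref{lem:calculus}(ii) gives a probe $c'$ for $\alpha$ with
\[
\Theta'(\kappa(a))=\Psi_{c'}(\omega(a^\infty))=c'^*\iota((a^\infty)^\infty)c',\qquad a\in\tilde A.
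\]
These elements form a separable subset of $A_\infty$.
Multiplying $c'$ on the right by an element from Lemma~\ref{lem:basic}(i), we may assume that $c'\in A_\infty^\alpha$.
Since $a\mapsto(a^\infty)^\infty$ is a repeat, Lemma~\ref{lem:rows}(ii) gives $v_1\in A_\infty^\alpha$ with $\Theta'(\kappa(a))=v_1^*\iota(a)v_1$ for all $a\in\tilde A$.

By Lemma~\ref{lem:calculus}(iii), $\Theta\circ\Theta'$ is a lift of the identity map on $\Q(B)$.
Proposition~\ref{prop:dominate} therefore gives $v_2\in B_\infty^\beta$ with $\kappa(a)=v_2^*\Theta(\Theta'(\kappa(a)))v_2$ for all $a\in\tilde A$.
Take $v=\Theta(v_1)v_2$.
\end{proof}


\section{Rigidity}

In this section we prove that lifts are unique on $A$, and then deduce the main result.

\begin{theorem}\label{thm:uniqueness}
Suppose that $A$ is exact and that $\alpha$ and $\beta$ are equivariantly $\Oi$-stable.
Let $\Theta_1$ and $\Theta_2$ be lifts of the same equivariant isomorphism $\Phi:\Q(A)\to\Q(B)$.
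Then there is $W\in\U(\1+B_\infty^\beta)$ with
\[
W\Theta_1(\iota(a))W^*=\Theta_2(\iota(a)),\qquad a\in A.
\]
\end{theorem}
\begin{proof}
Write $\sigma_i=\Theta_i\circ\iota:\M(A)\to\R(B)$, and define
\[
\tau:A\to M_2(\R(B)),\qquad\tau(a)=\sigma_1(a^\infty)\otimes e_{11}+\sigma_2(a^\infty)\otimes e_{22}.
\]
Consider the unital \Cs-algebra $\mathcal D=M_2(\R(B)^\beta)\cap\tau(A)'$ and its ideals
\[
\mathcal N=\{d\in\mathcal D\mid d\tau(A)\subseteq M_2(B_\infty)\},\qquad\mathcal N_0=\{d\in\mathcal D\mid d\tau(A)=0\}.
\]
Let $p_i=\sigma_i(t_1t_1^*)$ and $P_i=p_i\otimes e_{ii}$.
Since $t_1t_1^*a^\infty=t_1at_1^*\in A$ for $a\in A$, the projections $P_1$ and $P_2$ lie in $\mathcal N$.
We shall show that they are equivalent in $\mathcal N/\mathcal N_0$.

\emph{Step 1: One has $[P_1]=[P_2]$ in $K_0(\mathcal N)$.}
Using the shift $S$ from Notation~\ref{not:repeat}, put
\[
T_i=\1+\sigma_i(S-\1)\otimes e_{ii}\in\mathcal D.
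\]
This is an isometry with $\1-T_iT_i^*=P_i$.
Let $u_n^{(i)}$ be the isometries from (L1) for $\Theta_i$.
By Lemma~\ref{lem:basic}(ii), there is $u\in\R(B)^\beta$ with $\omega_n(u)=u_n^{(2)}u_n^{(1)*}$ for all $n$.
Modulo $B_\infty$, we then have
\begin{equation}\label{eq:u}
u^*u=\sigma_1(\1),\qquad uu^*=\sigma_2(\1),\qquad u\sigma_1(x)=\sigma_2(x)u\quad(x\in\M(A)).
\end{equation}
Choose $h\in B_\infty^\beta$ that commutes with all $\sigma_2(a^\infty)$ and acts as a unit on all $u\sigma_1(a^\infty)-\sigma_2(a^\infty)u$, for $a\in A$.
Replacing $u$ by $(\1-h)u$ preserves \eqref{eq:u} and ensures that $Y=u\otimes e_{21}\in\mathcal D$.
By \eqref{eq:u}, the image of $Y+Y^*+\1-Y^*Y-YY^*$ in $\mathcal D/\mathcal N$ is a unitary that conjugates the image of $T_1$ to that of $T_2$.
The index map $K_1(\mathcal D/\mathcal N)\to K_0(\mathcal N)$ sends the class of $T_i$ to $-[P_i]$, which proves the claim.

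\emph{Step 2: Each $P_k$ is full in $\mathcal N/\mathcal N_0$.}
Let $d\in\mathcal N$.
Choose a positive contraction $h\in B_\infty^\beta$ that commutes with $\sigma_i(a^\infty)$ for $a\in\tilde A$ and $i=1,2$, and acts as a unit on all matrix entries of $d\tau(A)$.
Then $H=h\otimes\1\in\mathcal N$ and $d-H^2d\in\mathcal N_0$.
It suffices to show that for $i=1,2$, the element $h^2\otimes e_{ii}$ lies in the ideal generated by $P_k$ and $\mathcal N_0$.

The map $a\mapsto\Delta(\iota(a^\infty))$ is conjugate to $a\mapsto\omega(a^\infty)$ by a fixed unitary.
Hence (L2) and Lemma~\ref{lem:probe-sum} give a probe $c$ with $\sigma_i(a^\infty)=\Psi_c(\Phi(\omega(a^\infty)))$ for $a\in\tilde A$.
Apply Corollary~\ref{cor:maximal} to $\Theta_k$ and the compact probe $ch$, and multiply the resulting element on the left by $\sigma_k(t_1)$.
We obtain $v=p_kv\in B_\infty^\beta$ with
\begin{equation}\label{eq:v}
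v^*\sigma_k(a^\infty)v=h^2\sigma_i(a^\infty),\qquad a\in\tilde A.
\end{equation}
In particular $v^*v=h^2\sigma_i(\1)$.
Let $a\in A$ and $y=\sigma_k(a^\infty)v-v\sigma_i(a^\infty)$.
By \eqref{eq:v}, the four terms in the expansion of $y^*y$ all equal $h^2\sigma_i((a^*a)^\infty)$, two with each sign.
So $y=0$, which means that $V=v\otimes e_{ki}$ lies in $\mathcal N$.
Finally, $V^*P_kV=h^2\sigma_i(\1)\otimes e_{ii}$ agrees with $h^2\otimes e_{ii}$ modulo $\mathcal N_0$.

\emph{Step 3: Comparison.}
Theorem~\ref{thm:LPS}, applied to $c_0(\N,B)$, gives a unital copy of $\Oi$ in $\R(B)^\beta$ that commutes with $p_k$ and with $\sigma_k(a^\infty)$ for $a\in A$.
Hence $P_k$ is properly infinite in $\mathcal N$.
By Theorem~\ref{thm:Cuntz}, the images of $P_1$ and $P_2$ in $\mathcal N/\mathcal N_0$ are equivalent.
Lift a partial isometry that implements this equivalence to a contraction in $P_2\mathcal NP_1$, and write it as $v\otimes e_{21}$.
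For $a\in A$, we have
\begin{gather*}
v\sigma_1(a^\infty)=\sigma_2(a^\infty)v,\\
v^*v\sigma_1(a^\infty)=p_1\sigma_1(a^\infty),\qquad vv^*\sigma_2(a^\infty)=p_2\sigma_2(a^\infty).
\end{gather*}
Since $a^\infty t_1=t_1a$, the contraction $\sigma_2(t_1)^*v\sigma_1(t_1)$ satisfies the hypotheses of Lemma~\ref{lem:basic}(iii) for the restrictions of $\sigma_1$ and $\sigma_2$ to $A$.
That lemma provides $W$.
\end{proof}

The following is a version of intertwining by reparametrization; compare \cite[Theorem 4.3]{Gab20} and \cite[Section 4]{Sza21}.
We include the short proof.

\begin{lemma}\label{lem:reparam}
Let $\sigma:A\to B_\infty$ be an equivariant $*$-homomorphism.
Suppose that for every strictly increasing $r:\N\to\N$, the maps $\sigma$ and $r^*\circ\sigma$ are conjugate by a unitary in $\1+B_\infty^\beta$.
Then there are a proper cocycle morphism $(\f,u):(A,\alpha)\to(B,\beta)$ and $V\in\U(\1+B_\infty)$ with
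\[
V\sigma(a)V^*=\iota(\f(a)),\qquad V\beta_g(V)^*=\iota(u_g)\qquad(a\in A,\ g\in G).
\]
\end{lemma}
\begin{proof}
Represent $\sigma$ by maps $\sigma_n:A\to B$.
Choose increasing finite sets $F_k\subset A$ with dense union.
We claim that for each $k$ there is $N_k$ such that for all $m,n\geq N_k$, some $v\in\U(\1+B)$ satisfies
\[
\|v\sigma_m(a)v^*-\sigma_n(a)\|\leq2^{-k},\qquad\|\beta_g(v)-v\|\leq2^{-k}\qquad(a\in F_k,\ g\in K_k).
\]
Otherwise there are strictly increasing $r_1$ and $r_2$ such that no pair $(r_1(l),r_2(l))$ admits such a unitary.
This is impossible, because $r_1^*\circ\sigma$ and $r_2^*\circ\sigma$ are conjugate by a unitary in $\1+B_\infty^\beta$, which is represented by unitaries in $\1+B$.

Choose a strictly increasing $r$ with $r(k)\geq N_k$, and let $v_k$ be such a unitary for $m=r(k+1)$ and $n=r(k)$.
Put $V_k=v_1\cdots v_{k-1}$.
Then $V_k\sigma_{r(k)}(a)V_k^*$ converges for $a\in\bigcup_kF_k$, and hence for all $a\in A$ because $\sigma$ is contractive.
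Also, $V_k\beta_g(V_k)^*$ converges uniformly on compact sets.
The limits $\f(a)$ and $u_g$ form a proper cocycle morphism.
Take $V=(V_k)_kW$, where $W\in\U(\1+B_\infty^\beta)$ conjugates $\sigma$ to $r^*\circ\sigma$.
\end{proof}

We can now prove the main theorem.
Theorem~\ref{thm:A} is obtained by applying it to $\alpha\otimes\id_\K$ and $\beta\otimes\id_\K$.

\begin{theorem}\label{thm:main}
Let $\alpha:G\curvearrowright A$ and $\beta:G\curvearrowright B$ be strongly stable actions on separable exact \Cs-algebras, and suppose that $\alpha$ is equivariantly $\Oi$-stable.
Then $\Q(A)$ and $\Q(B)$ are equivariantly isomorphic if and only if $\alpha$ and $\beta$ are properly cocycle conjugate.
\end{theorem}
\begin{proof}
The cocycle of a proper cocycle conjugacy is trivial in the corona, so such a conjugacy induces an equivariant isomorphism of coronas.

Conversely, let $\Phi:\Q(A)\to\Q(B)$ be an equivariant isomorphism.
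We may assume that $A$ and $B$ are nonzero.
By Theorem~\ref{thm:LPS}, $\beta$ is also equivariantly $\Oi$-stable.
Theorem~\ref{thm:lift} provides lifts $\Theta$ of $\Phi$ and $\Theta'$ of $\Phi^{-1}$.
Consider the equivariant $*$-homomorphisms
\[
\sigma=\Theta\circ\iota:A\to B_\infty,\qquad\sigma'=\Theta'\circ\iota:B\to A_\infty.
\]
By Lemma~\ref{lem:calculus}(iv) and Theorem~\ref{thm:uniqueness}, both satisfy the hypothesis of Lemma~\ref{lem:reparam}.
Let $(\f,u)$ and $V$ be the resulting data for $\sigma$, and let $(\psi,u')$ and $V'$ be those for $\sigma'$.

By parts (i) and (iii) of Lemma~\ref{lem:calculus}, both $\Theta'\circ\Theta$ and $\id_{\R(A)}$ are lifts of $\id_{\Q(A)}$.
Theorem~\ref{thm:uniqueness} gives $W\in\U(\1+A_\infty^\alpha)$ with $W\iota(a)W^*=\Theta'(\sigma(a))$ for $a\in A$.
Let $\Theta^+$ denote the unital extension of $\Theta'\!\restriction_{B_\infty}$, and put
\[
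Y=V'\Theta^+(V)W\in\U(\1+A_\infty).
\]
For $a\in A$ and $g\in G$, we compute
\begin{align*}
Y\iota(a)Y^*&=V'\Theta'(V\sigma(a)V^*)V'^*=V'\sigma'(\f(a))V'^*=\iota(\psi(\f(a))),\\
Y\alpha_g(Y)^*&=V'\Theta^+(\iota(u_g))\alpha_g(V')^*=\iota(\psi(u_g))V'\alpha_g(V')^*=\iota(\psi(u_g)u_g').
\end{align*}
The second formula shows that the orbit map of $Y$ is norm-continuous.
By \cite{Bro00}, any representing sequence of unitaries $Y_n\in\1+A$ has equicontinuous orbit maps.
Hence $Y_n\alpha_g(Y_n)^*\to\psi(u_g)u_g'$ uniformly on compact sets.
Thus $(\psi,u')\circ(\f,u)$ is properly approximately unitarily equivalent to $(\id_A,\1)$.
By symmetry, the corresponding statement holds for the other composition.
Theorem~\ref{thm:Elliott} finishes the proof.
\end{proof}


\section{Concluding remarks}

We first record the consequences of the main result.

\begin{proof}[Proof of Corollary~\ref{cor:B}]
The first statement is Theorem~\ref{thm:main} for the trivial group.
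For the second, a simple $\Oi$-stable \Cs-algebra is purely infinite.
If it is also separable and non-unital, then it is stable by Zhang's dichotomy \cite[Proposition 4.1.3]{Ror02}.
\end{proof}

Every action of a countable amenable group on a Kirchberg algebra is equivariantly $\Oi$-stable \cite{Sza18b}.
Theorem~\ref{thm:A} therefore gives the following statement, which requires no outerness.

\begin{corollary}
Let $G$ be a countable amenable group, $\alpha:G\curvearrowright A$ an action on a Kirchberg algebra, and $\beta:G\curvearrowright B$ an action on a separable exact \Cs-algebra.
If $\Q(A\otimes\K)$ and $\Q(B\otimes\K)$ are equivariantly isomorphic, then $\alpha\otimes\id_\K$ and $\beta\otimes\id_\K$ are cocycle conjugate.
\end{corollary}

One cannot expect $\Phi$ itself to be induced by the isomorphism constructed in Theorem~\ref{thm:main}.
Indeed, under the Continuum Hypothesis the corona of a nonzero separable stable \Cs-algebra has $2^{2^{\aleph_0}}$ automorphisms \cite{CF14}.
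The construction is nevertheless canonical.
We state this for the trivial group, writing $\overline{\mathrm{Inn}}(A)$ for the group of automorphisms that are pointwise limits of conjugations by unitaries in $\1+A$.

\begin{corollary}
Let $A$ be a separable, stable, exact, $\Oi$-stable \Cs-algebra.
There is a group homomorphism $\Aut(\Q(A))\to\Aut(A)/\overline{\mathrm{Inn}}(A)$ that sends the automorphism induced by any $\f\in\Aut(A)$ to the class of $\f$.
\end{corollary}
\begin{proof}
Let $\Theta$ be a lift of $\Phi\in\Aut(\Q(A))$.
The proof of Theorem~\ref{thm:main} gives $\f\in\Aut(A)$ such that $\Theta\circ\iota$ and $\iota\circ\f$ are conjugate on $A$ by a unitary in $\1+A_\infty$.
The class of $\f$ depends only on $\Phi$ by Theorem~\ref{thm:uniqueness}, and it is multiplicative in $\Phi$ by Lemma~\ref{lem:calculus}(iii).

Suppose that $\Phi$ is induced by $\f\in\Aut(A)$, and let $\Theta$ apply $\f$ in each coordinate.
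Then (L1) is clear.
The maps $\Delta\circ\Theta$ and $\Phi\circ\Delta$ are unitarily conjugate, so (L2) follows from \eqref{eq:ell} and Lemma~\ref{lem:probe-sum}.
Thus $\Theta$ is a lift of $\Phi$, and $\Theta\circ\iota=\iota\circ\f$.
\end{proof}

\begin{remark}
We do not know whether exactness or $\Oi$-stability can be removed from Theorem~\ref{thm:A}.
Exactness is used only through Lemma~\ref{lem:exact}, so the theorem holds for all separable \Cs-algebras whose stabilizations satisfy the conclusion of that lemma.
The existence of lifts does not use $\Oi$-stability, but their uniqueness does.
In the stably finite case, traces prevent the compression of unboundedly many copies in Lemma~\ref{lem:rows}, and the projections in the proof of Theorem~\ref{thm:uniqueness} need not be full.
An extension to equivariantly $\mathcal Z$-stable actions would therefore require a further idea.
\end{remark}


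\end{document}
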